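\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[textwidth=16cm,hmarginratio=1:1]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bfm}{\mathbf m}
\newcommand{\Rt}{\widetilde R}
\newcommand{\dw}{\operatorname{dw}}

\title[Complete cd-indices of Bruhat intervals]{Nonnegativity of
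complete cd-indices of Bruhat intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
We prove that the complete $\bc\bd$-index of a Bruhat interval has
nonnegative coefficients for every Coxeter group, as conjectured by
Billera and Brenti. The proof adjoins three auxiliary generators,
dehomogenizes the roots with respect to them, and identifies each
coefficient with a number of Bruhat paths thickened by half-planes.
By inserting auxiliary letters into reduced words, we also prove the
conjecture of Brenti and Caselli that degree and parity impose the only
linear relations on these coefficients.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The complete $\bc\bd$-index was introduced by Billera--Brenti \cite{BB}
in their study of Kazhdan--Lusztig polynomials. For elements $u<v$ of a
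Coxeter group $W$, it is a polynomial $\Psi_{u,v}$ in noncommuting
variables $\bc$ and $\bd$, of degrees $1$ and $2$, which enumerates the
paths from $u$ to $v$ in the Bruhat graph by their descent sets. It
determines the $R$-polynomial and the Kazhdan--Lusztig polynomial of the
interval by explicit linear formulas. Its component of top degree is the
ordinary $\bc\bd$-index of the poset $[u,v]$. Billera--Brenti
conjectured that all its coefficients are nonnegative
\cite[Conjecture~6.1]{BB}; see also the surveys \cite{Billera,Brenti}.
This paper concerns the signs of these coefficients and the linear
relations among them.

In top degree, nonnegativity is a case of Karu's theorem on
Gorenstein$^*$ posets \cite{Karu06}, which extends Stanley's theorem on
polytopes \cite{Stanley}. In arbitrary degree, Karu proved it for
monomials containing at most one $\bd$, and reduced the general case to a
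conjectural flip condition \cite{Karu13}. Fan--He treated the monomials
$\bd\bc^i\bd\bc^j$ \cite{FanHe}, and Blanco computed the index of
dihedral intervals \cite{Blanco}. As for linear relations, Reading showed
that there are none in top degree \cite{Reading}. Brenti--Caselli
excluded relations among the coefficients of any one degree, and
conjectured that mixing degrees produces none either \cite{BC}. We know
of no earlier proof of either conjecture. The recent work \cite{OpenAI}
on combinatorial invariance addresses a different question and is not
used here.

We prove both conjectures. Our use of auxiliary generators resembles the thickening
construction of Bao--He \cite{BaoHe}, in the form used by Bi for bosonic
extensions \cite{Bi}; see also \cite{Qin,FangHe}. There one adjoins
auxiliary vertices, called separators, to the Dynkin diagram and inserts
them into a word. Each root acquires a separator degree, and the original
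object is recovered by dehomogenization. For the Brenti--Caselli
conjecture, we insert separators into reduced words and work with the
resulting intervals. For the Billera--Brenti conjecture, we need only the
separator degrees of the roots, and no further property of the larger
group. The other ingredients are Lee's method of sweeping a polytope
\cite{Lee}, a form of which Karu applied to Bruhat intervals
\cite{Karu13}, and the operator form of Dyer's theory of reflection
orders \cite{Dyer93,BFP}.

Two obstacles separate Bruhat intervals from polytopes. First, Lee's
induction sweeps every hyperplane section of a polytope a second time.
An interval has no such sections, and a reflection order supplies only
one sweep. We replace the section by a matrix and use the separators to
sweep it in a new direction. The outcome is the slice formula of
Proposition~\ref{pro:slice}.

Second, the roots along a Bruhat path may be linearly dependent, so the
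new sweep has ties for every choice of separators. The slice formula
confines each tie to the cosets of one dihedral reflection subgroup.
Such a coset has at most two elements of each length. We break the tie by
giving one of them an open half-plane and the other its closure.\\

\noindent
The construction is as follows. Adjoin three separators
$\infty_1,\infty_2,\infty_3$, with generic pairings against the simple
roots of $W$. Placing them in front of every word gives each positive
root $\beta$ a separator degree
$(\deg_1\beta,\deg_2\beta,\deg_3\beta)\in\RR_{>0}^3$. Its
dehomogenization is the point
\[
\pi(\beta)=\Bigl(\frac{\deg_1\beta}{\deg_3\beta},
\frac{\deg_2\beta}{\deg_3\beta}\Bigr)\in\RR^2 .
\]
A \emph{thickened path} is a Bruhat path divided into steps, with a
half-plane inserted between consecutive steps. A $\bc$-step is one edge
whose root lies in the current half-plane. The boundary is then
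translated just past that root. A $\bd$-step consists of two edges, and
is allowed when the boundary separates its first root from the first root
of a companion path. The boundary is then turned onto the line through
these roots. The first step is a $\bc$-step, and the remaining steps
spell the \emph{type} of the path. The precise rules are in
Definition~\ref{def:thickened-path}.

\begin{theorem}[{Theorem~\ref{thm:count}}]
For every Coxeter group and all $u<v$, the coefficient of a
$\bc\bd$-monomial $\bfm$ in $\Psi_{u,v}$ is the number of thickened paths
of type $\bfm$ from $u$ to $v$. In particular, it is nonnegative.
\end{theorem}

The proof also compares an interval with its upper subintervals. Write
$\Rt_{u,z}(x)\in\N[x]$ for the normalized $R$-polynomial.

\begin{theorem}[{Corollary~\ref{cor:monotone}}]
For $u\le z<v$, the polynomial
$\Psi_{u,v}-\Rt_{u,z}(\bc)\,\Psi_{z,v}$ has nonnegative coefficients.
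\end{theorem}

Let $\mathcal A_n$ be the free abelian group on the $\bc\bd$-monomials of
degree $n$. The complete $\bc\bd$-index of an interval of length $n+1$
belongs to
\[
\mathcal P_n:=\mathcal A_n\oplus\mathcal A_{n-2}\oplus
\mathcal A_{n-4}\oplus\cdots .
\]
The next theorem is an integral form of the Brenti--Caselli conjecture.

\begin{theorem}[{Theorem~\ref{thm:span}}]
For every $n\ge0$, the complete $\bc\bd$-indices of the Bruhat intervals
of length $n+1$ generate $\mathcal P_n$ as an abelian group. Intervals in
right-angled Coxeter groups suffice.
\end{theorem}

Section~\ref{sec:graphs} reviews Bruhat graphs and the complete
$\bc\bd$-index. Section~\ref{sec:dihedral} establishes two identities on
dihedral cosets. Section~\ref{sec:thickening} introduces the separators
and derives the slice formula. Section~\ref{sec:main} contains the proofs
of the three theorems above, together with two examples.
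Appendix~\ref{sec:appendix} fixes our conventions for roots and
$R$-polynomials.

\medskip
\noindent\textbf{Use of AI.}
This manuscript, including its proofs, was produced by an AI system.

\section{Bruhat graphs}\label{sec:graphs}

Let $(W,S)$ be a Coxeter system with length function $\ell$. Let $\Phi^+$
be the set of positive roots in its geometric representation $V$. Every
Bruhat interval lies in a finitely generated standard parabolic subgroup,
so we assume that $S$ is finite. We write $\N=\Z_{\ge0}$.

\subsection{Reflection orders}

The \emph{Bruhat graph} has vertex set $W$. It has an edge
$y\xrightarrow{\beta}z$ with \emph{label} $\beta\in\Phi^+$ whenever
$z=s_\beta y$ and $\ell(z)>\ell(y)$. Paths are always directed, and
$y\le z$ means that there is a path from $y$ to $z$. Consecutive labels
of a path are distinct.

A \emph{reflection order} is a total order $\prec$ on $\Phi^+$ in which a
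root that is a positive combination of two other positive roots lies
between them. A path is \emph{increasing} or \emph{decreasing} if its
sequence of labels is so. Paths with at most one edge are both. We write
$|\Delta|$ for the number of edges of a path $\Delta$.

\begin{theorem}[{\cite{Dyer93}; \cite[Theorem~5.3.4]{BjB}}]
\label{thm:dyer}
For every reflection order and all $y,z\in W$, we have
$\Rt_{y,z}(x)=\sum_\Delta x^{|\Delta|}$, where $\Delta$ runs over the
increasing paths from $y$ to $z$.
\end{theorem}

\subsection{The complete cd-index}

In the free ring $\Z\langle\ba,\bb\rangle$, put
\[
\bc=\ba+\bb,\qquad \bd=\ba\bb+\bb\ba,\qquad \be=\ba-\bb .
\]
The elements $\bc$ and $\bd$ generate a free subring. Fix a reflection
order. The \emph{descent word} $\dw(\Delta)$ of a path with labels
$\beta_1,\ldots,\beta_k$, where $k\ge1$, has $k-1$ letters. Its $i$th
letter is $\ba$ if $\beta_i\prec\beta_{i+1}$, and $\bb$ otherwise.

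\begin{definition}
For $y<z$, the \emph{complete $\bc\bd$-index} of $[y,z]$ is
$\Psi_{y,z}=\sum_\Delta\dw(\Delta)$, the sum being over all paths from
$y$ to $z$. We set $\Psi_{y,z}=0$ unless $y<z$.
\end{definition}

\begin{theorem}[{\cite{BB}}]\label{thm:BB}
The element $\Psi_{y,z}$ does not depend on the reflection order. If
$y<z$ and $\ell(z)-\ell(y)=n+1$, then $\Psi_{y,z}\in\mathcal P_n$.
\end{theorem}

For $y<w$, put $\theta_{y,w}(x)=x^{-1}\Rt_{y,w}(x)\in\Z[x]$. The
following standard recursion expresses $\Psi_{y,z}$ through the
polynomials $\Rt$ of the subintervals of $[y,z]$.

\begin{lemma}\label{lem:chain}
For $y<z$, we have
\begin{equation}\label{eq:chain}
\Psi_{y,z}=\sum_{y<w\le z}\theta_{y,w}(\be)\,
\bigl(\delta_{w,z}+\bb\,\Psi_{w,z}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta$ have $k$ edges, and let $\Delta_{>j}$ be obtained by removing
the first $j$ of them. Suppose that $k\ge2$. If the first two labels
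decrease, then $\dw(\Delta)=\bb\dw(\Delta_{>1})$. If they increase, then
$\dw(\Delta)=\bb\dw(\Delta_{>1})+\be\dw(\Delta_{>1})$. Induction on $k$
gives
\[
\dw(\Delta)=\sum_j\be^{j-1}f_j,\qquad
f_j=\bb\dw(\Delta_{>j})\quad(j<k),\qquad f_k=1,
\]
where $j\in\{1,\ldots,k\}$ runs over the indices for which the first $j$
labels increase. Sum over $\Delta$, group the terms by the endpoint $w$
of the $j$th edge, and apply Theorem~\ref{thm:dyer}.
\end{proof}

\subsection{Edge matrices}

Fix $u<v$ and put $J=[u,v]$. A path whose endpoints lie in $J$ is
contained in $J$. Let $B\subseteq\Phi^+$ be the finite set of labels of
the edges in $J$. For $A\subseteq B$, write $A^c=B\setminus A$.

Let $\mathcal M$ be the ring of integer matrices indexed by $J\times J$.
Following \cite{BFP}, define $E_\beta\in\mathcal M$ for $\beta\in B$ by
letting $(E_\beta)_{y,z}$ be $1$ if $y\xrightarrow{\beta}z$, and $0$
otherwise. Then $E_\beta^2=0$. Put
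\[
R=\bigl(\Rt_{y,z}(x)\bigr)_{y,z\in J}\in\mathcal M[x],\qquad
\Psi=\bigl(\Psi_{y,z}\bigr)_{y,z\in J}\in\mathcal M\langle\ba,\bb\rangle .
\]
The variables commute with $\mathcal M$. Theorem~\ref{thm:dyer} says that
\begin{equation}\label{eq:R-product}
R=\prod_{\beta\in B}(1+xE_\beta),
\end{equation}
with the factors written from left to right in any reflection order.

For $T\in\mathcal M[x]$, set
\[
\langle T\rangle:=T(\be)\,(1+\bb\Psi).
\]
This map is additive. For $M\in\mathcal M$, it satisfies
\begin{equation}\label{eq:bracket}
\langle MT\rangle=M\langle T\rangle,\qquad
\langle xT\rangle=\be\langle T\rangle,\qquad
\langle x^{-1}(R-1)\rangle=\Psi,
\end{equation}
where the last identity is Lemma~\ref{lem:chain}.

\section{Dihedral cosets}\label{sec:dihedral}

In this section, $P\subseteq V$ is a plane spanned by two elements of $B$.
Put $\Phi_P^+=\Phi^+\cap P$ and $B_P=B\cap P$, and let $W_P$ be generated
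by the reflections $s_\beta$ with $\beta\in\Phi^+_P$. A \emph{$P$-edge} is
an edge with label in $P$, and a \emph{$P$-path} is a path of $P$-edges.

\subsection{Rising and falling vertices}

\begin{theorem}[{\cite{Dyer90};
\cite[Theorem~1.4 and Remark~3.2]{Dyer91};
\cite[Section~2]{Dyer93}}]\label{thm:cosets}
The group $W_P$ is a dihedral Coxeter group with reflections $s_\beta$,
$\beta\in\Phi_P^+$. It has Coxeter generators $s,t$ with the following
properties.
\begin{enumerate}
\item Each right coset of $W_P$ contains a unique element $y_0$ such that
$g\mapsto gy_0$ is a label-preserving isomorphism from the Bruhat graph of
$(W_P,\{s,t\})$ onto the graph of $P$-edges on that coset.
\item The set $\Phi_P^+$ has exactly two reflection orders. In terms of
reflections, they are
$s\prec sts\prec ststs\prec\cdots\prec tstst\prec tst\prec t$
and its reverse.
\end{enumerate}
\end{theorem}

For each $P$, we fix which of the two generators is called $s$. Let
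$m\in\{2,3,\ldots,\infty\}$ be the order of $st$, and put
\[
g_{2k}=(st)^k,\qquad g_{2k+1}=(st)^ks\qquad(k\in\Z).
\]
For $|n|\le m$, the element $g_n$ has length $|n|$ in $W_P$. For odd $k$,
we have $g_kg_n=g_{k-n}$. Hence the edges of the Bruhat graph of $W_P$ are
\begin{equation}\label{eq:dihedral-edges}
g_i\longrightarrow g_n\qquad(|i|<|n|\le m,\ \ n-i\text{ odd}),
\end{equation}
and the reflection attached to such an edge is $g_{i+n}$.

A vertex $w=g_ny_0$ is \emph{interior} if $0<|n|<m$. Its \emph{companion}
is then $w^*=g_{-n}y_0$. The \emph{mark} of $w$ is $1$ if $0<n<m$, and all
other vertices have mark $0$. These notions depend on $P$. The vertices
$w$ and $w^*$ have different marks. By \eqref{eq:dihedral-edges}, they
have the same predecessors and the same successors along $P$-edges.

Every vertex of a $P$-path other than its endpoints is interior. Replacing
any set of these vertices by their companions gives another $P$-path with
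the same endpoints. In particular, this operation preserves the set of
$P$-paths in $J$.

Fix one of the two reflection orders of $\Phi_P^+$. An interior vertex is
\emph{rising} if the labels of all $P$-edges entering it precede the labels
of all $P$-edges leaving it. It is \emph{falling} if it is rising for the
reverse order.

\begin{lemma}\label{lem:rising}
Of two companions, one is rising and the other is falling. If $w$ is
rising and $y\xrightarrow{\beta}w$, $y\xrightarrow{\beta^*}w^*$ are
$P$-edges, then $\beta\prec\beta^*$.
\end{lemma}

\begin{proof}
Interchanging $s$ and $t$ reverses the order and replaces $g_n$ by
$g_{-n}$. We may therefore assume that the order is
\[
g_1\prec g_3\prec\cdots\prec g_{-3}\prec g_{-1}.
\]
For finite $m$, this means $g_1\prec g_3\prec\cdots\prec g_{2m-1}$, with
indices taken modulo $2m$.

Let $0<n<m$. An edge entering $g_n$ has index $i+n$ with $|i|<n$, so its
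reflection is one of $g_1,g_3,\ldots,g_{2n-1}$. There are $n$ such edges,
and they use all these reflections. The edges leaving $g_n$ use other
reflections. Thus $g_n$ is rising, and $g_{-n}$ is falling by symmetry.

The edges from $g_i$ to $g_n$ and $g_{-n}$ have indices $i+n>0$ and
$i-n<0$. If $m$ is finite, we also have $i+n<2m+i-n<2m$. In both cases
$g_{i+n}\prec g_{i-n}$.
\end{proof}

\subsection{Two identities in rank two}

The first identity is the Yang--Baxter relation of \cite{Dyer93,BFP}. We
include the proof, since its bijection is needed again.

\begin{lemma}\label{lem:YB}
The product $R_P:=\prod_{\beta\in B_P}(1+xE_\beta)$ is the same for the
two reflection orders of $\Phi_P^+$.
\end{lemma}

\begin{proof}
The two products enumerate the increasing and the decreasing $P$-paths in
$J$. A $P$-path is increasing exactly when all its vertices other than the
endpoints are rising. Replacing these vertices by their companions is a
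bijection onto the decreasing $P$-paths with the same endpoints and the
same number of edges.
\end{proof}

An \emph{end segment} of $B_P$ is a subset $C$ that is a final segment for
one of the two reflection orders. Put
$\Theta_P(C)=\prod_{\beta\in C}(1+xE_\beta)$, with the factors written in
that order. Only $\emptyset$ and $B_P$ are final segments for both orders,
so $\Theta_P(C)$ is well defined by Lemma~\ref{lem:YB}. The complement of
an end segment is an end segment. Set
\[
D_P(C)=R_P-\Theta_P(C)-\Theta_P(B_P\setminus C)+1 .
\]
Note that $D_P(\emptyset)=0$.

\begin{definition}\label{def:crossing}
A $P$-path $y\to w\to z$ in $J$ \emph{crosses} $C$ if the label of
$y\to w$ is not in $C$ and the label of $y\to w^*$ is in $C$. For
$\varepsilon\in\{0,1\}$, let $M_P^\varepsilon(C)\in\mathcal M$ be the
following matrix. If $z$ has mark $\varepsilon$, its $(y,z)$-entry is the
number of such paths from $y$ to $z$. Its other entries are zero.
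\end{definition}

\begin{proposition}\label{pro:rank-two}
For every end segment $C$ of $B_P$, we have
\[
D_P(C)=x^2\bigl(M_P^0(C)+M_P^1(C)R_P\bigr)
      =x^2\bigl(M_P^0(C)R_P+M_P^1(C)\bigr).
\]
\end{proposition}

\begin{proof}
Use a reflection order for which $C$ is a final segment, and abbreviate
$M^\varepsilon=M_P^\varepsilon(C)$. All paths below are $P$-paths in $J$
with at least one edge, counted with weight $x^{|\Delta|}$.

The matrix $R_P-\Theta_P(C)$ enumerates the increasing paths whose first
label is not in $C$. The matrix $\Theta_P(B_P\setminus C)-1$ enumerates
the decreasing paths whose first label is not in $C$. Their difference is
$D_P(C)$, and the paths with one edge cancel in it.

Consider an increasing path $y\to w\to\cdots$ with at least two edges. Let
$\beta$ and $\beta^*$ be the labels of $y\to w$ and $y\to w^*$. This path
contributes to the first matrix if $\beta\notin C$. The decreasing path
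paired with it in Lemma~\ref{lem:YB} contributes to the second matrix if
$\beta^*\notin C$. Since $\beta\prec\beta^*$ by Lemma~\ref{lem:rising},
the second condition implies the first. Thus $D_P(C)$ enumerates the
increasing paths whose first two edges cross $C$.

If $y\to w\to z$ crosses $C$, then $w$ is rising by
Lemma~\ref{lem:rising}, so this path is increasing. Its concatenation with
a further increasing path is increasing exactly when $z$ is rising. All
rising vertices have the same mark $\varepsilon$. A vertex $z$ that is
entered by a $P$-edge and is not interior has no outgoing $P$-edge.
Therefore
\[
D_P(C)=x^2\bigl(M^0+M^1+M^\varepsilon(R_P-1)\bigr).
\]

Finally, $M^0(R_P-1)$ and $M^1(R_P-1)$ enumerate the paths
$y\to w\to z\to\cdots$ with at least three edges for which the first two
edges cross $C$ and the part starting at $z$ is increasing. In the first
matrix $z$ has mark $0$, and in the second it has mark $1$. Replacing $z$
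by $z^*$ preserves the two conditions and changes the mark. Hence
$M^0(R_P-1)=M^1(R_P-1)$, and both formulas follow.
\end{proof}

\section{Thickening and the slice formula}\label{sec:thickening}

\subsection{Separators and dehomogenization}

Choose real numbers $n_{p,s}>1$ for $p\in\{1,2,3\}$ and $s\in S$. Enlarge
$V$ by three simple roots $\alpha_{\infty_p}$, and extend its bilinear
form by
\[
(\alpha_{\infty_p},\alpha_{\infty_q})=\delta_{p,q},\qquad
(\alpha_{\infty_p},\alpha_s)=-n_{p,s}.
\]
The new generators $s_{\infty_p}$ commute with one another and satisfy no
braid relation with $S$. Put $\omega=s_{\infty_1}s_{\infty_2}s_{\infty_3}$.
Multiplying the vertices of a Bruhat path on the left by $\omega$ changes
each label $\beta=\sum_sb_s\alpha_s$ into
\[
\omega\beta=\beta+\sum_{p=1}^3(\deg_p\beta)\,\alpha_{\infty_p},
\qquad \deg_p\beta=2\sum_{s\in S}n_{p,s}b_s>0 .
\]
We call $(\deg_1\beta,\deg_2\beta,\deg_3\beta)$ the \emph{separator degree}
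of $\beta$. It depends linearly on $\beta$. As in the introduction, put
\[
\pi(\beta)=(\deg_1\beta/\deg_3\beta,\ \deg_2\beta/\deg_3\beta).
\]

The separators are \emph{generic} if every linearly independent set of at
most three positive roots has linearly independent separator degrees.

\begin{lemma}\label{lem:plane}
Generic choices of $(n_{p,s})$ are dense. For a generic choice, the
following hold.
\begin{enumerate}
\item The map $\pi$ is injective on $\Phi^+$.
\item If two positive roots span the plane $P$ and $L_P$ is the line
through their images, then $\pi^{-1}(L_P)=\Phi_P^+$. The two orientations
of $L_P$ induce the two reflection orders of $\Phi_P^+$.
\item If $\xi$ is an affine function on $\RR^2$ and $\xi\circ\pi$ is
injective, then $\xi\circ\pi$ induces a reflection order on $\Phi^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Genericity consists of countably many conditions, each of which fails only
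on a proper algebraic subset. This proves density. Distinct positive roots
are linearly independent, which gives (1). Three images are collinear
exactly when the separator degrees are linearly dependent, so
$\pi^{-1}(L_P)=\Phi_P^+$. If $\gamma$ is a positive combination of $\beta$
and $\beta'$, then $\pi(\gamma)$ lies between $\pi(\beta)$ and
$\pi(\beta')$, because $\deg_3$ is positive on $\Phi^+$. This proves the
assertions on reflection orders.
\end{proof}

From now on, the separators are generic and we identify $\beta$ with
$\pi(\beta)$. Thus $B$ is a finite set of points in $\RR^2$. For a line
$L$, let $R_L$ be the product of the factors $1+xE_\beta$,
$\beta\in B\cap L$, in their order along $L$. By Lemmas~\ref{lem:YB}
and~\ref{lem:plane}, it does not depend on the orientation of $L$.

\subsection{Products over half-planes}

A nonconstant affine function $\xi$ on $\RR^2$ \emph{defines} a subset
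$A\subseteq B$ if it is positive on $A$ and negative on $A^c$. In this
case we call $A$ a \emph{cut} and put
\begin{equation}\label{eq:Theta}
\Theta(A)=\prod_{r>0}R_{\{\xi=r\}},
\end{equation}
with $r$ increasing from left to right. Only finitely many factors differ
from $1$. The complement of a cut is a cut.

\begin{lemma}\label{lem:Theta}
The matrix $\Theta(A)$ depends only on the cut $A$. Moreover,
$\Theta(\emptyset)=1$ and $\Theta(B)=R$.
\end{lemma}

\begin{proof}
The affine functions that are positive on $A$ and negative on $A^c$ form
an open convex subset of a three-dimensional space. It remains connected
when the line of constant functions is removed. It is therefore enough to
show that \eqref{eq:Theta} is locally constant in $\xi$.

Let $\xi'$ be close to $\xi$. Points of $B$ on different level lines of
$\xi$ keep their relative order. On a level line $L$ of $\xi$, the
function $\xi'$ is constant or strictly monotone. In either case, the
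points of $B\cap L$ contribute $R_L$ to the product for $\xi'$. Hence the
product is unchanged.

Since $\Phi^+$ is countable, the cut $B$ is defined by a function that is
injective on $\Phi^+$. Lemma~\ref{lem:plane} and \eqref{eq:R-product} now
give $\Theta(B)=R$.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $P$ be spanned by two elements of $B$. Let $A$ be the set of points of
$B$ lying strictly on a given side of $L_P$, and let $C$ be an end segment
of $B_P$. Then $A\cup C$ is a cut, and
\[
\Theta(A\cup C)=\Theta_P(C)\,\Theta(A).
\]
\end{lemma}

\begin{proof}
Let $\xi$ vanish on $L_P$ and be positive on the given side. Choose an
affine function $\zeta$ that is nonconstant on $L_P$, positive on $C$, and
negative on $B_P\setminus C$. For small $\epsilon>0$, the function
$\xi+\epsilon\zeta$ defines $A\cup C$. In the corresponding product, the
points of $C$ come first and contribute $\Theta_P(C)$. As in the preceding
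proof, the points of $A$ contribute $\prod_{r>0}R_{\{\xi=r\}}$. The case
$C=\emptyset$ identifies the last product with $\Theta(A)$.
\end{proof}

\subsection{The slice formula}

For a cut $A$, define
\begin{equation}\label{eq:D}
D(A)=R-\Theta(A)-\Theta(A^c)+1 .
\end{equation}
This matrix plays the role of a hyperplane section. Its constant and
linear terms in $x$ vanish, and $D(A^c)=D(A)$.

Affine coordinates $(\xi,\eta)$ on $\RR^2$ are \emph{adapted} to $A$ if
$\xi$ defines $A$ and is injective on $B$. Every cut has adapted
coordinates. Once they are chosen, write
\[
B_{>\beta}=\{\gamma\in B\mid\xi(\gamma)>\xi(\beta)\},\qquad
B_{<\beta}=\{\gamma\in B\mid\xi(\gamma)<\xi(\beta)\}
\]
for $\beta\in B$. These sets are cuts. If $P$ is spanned by two elements
of $B$, then $L_P$ has an equation $\eta=\mu\xi+\nu$. Let $P^\uparrow$ and
$P^\downarrow$ be the sets of points of $B$ with $\eta>\mu\xi+\nu$ and
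$\eta<\mu\xi+\nu$, respectively. Let $\Pi(A)$ be the set of planes spanned
by an element of $A$ and an element of $A^c$. Since $\xi$ is monotone on
$L_P$, the set $A\cap P$ is an end segment of $B_P$.

\begin{proposition}[Slice formula]\label{pro:slice}
For every cut $A$ and all coordinates adapted to it, we have
\[
D(A)=\sum_{P\in\Pi(A)}D_P(A\cap P)\,\Theta(P^\uparrow)
    =\sum_{P\in\Pi(A)}D_P(A\cap P)\,\Theta(P^\downarrow).
\]
\end{proposition}

\begin{proof}
List $B$ as $\beta_1,\ldots,\beta_N$ in increasing order of $\xi$, so that
$A^c=\{\beta_1,\ldots,\beta_k\}$. Put $h_i=1+xE_{\beta_i}$. Then
\[
\begin{aligned}
R-\Theta(A)&=h_1\cdots h_N-h_{k+1}\cdots h_N
  =\sum_{i\le k}xE_{\beta_i}h_{i+1}\cdots h_N,\\
\Theta(A^c)-1&=h_k\cdots h_1-1
  =\sum_{i\le k}xE_{\beta_i}h_{i-1}\cdots h_1 .
\end{aligned}
\]
Subtracting gives
\begin{equation}\label{eq:telescope}
D(A)=\sum_{\beta\in A^c}xE_\beta
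\bigl(\Theta(B_{>\beta})-\Theta(B_{<\beta})\bigr).
\end{equation}
For a plane $P$ spanned by two elements of $B$, the same computation on
$B_P$ gives
\begin{equation}\label{eq:telescope-P}
D_P(A\cap P)=\sum_{\beta\in A^c\cap P}xE_\beta
\bigl(\Theta_P(B_{>\beta}\cap P)-\Theta_P(B_{<\beta}\cap P)\bigr).
\end{equation}

Fix $\beta\in B$ and rotate a line about it. For $\mu\in\RR$, let
\[
H_\mu=\bigl\{\gamma\in B\bigm|
\eta(\gamma)-\eta(\beta)>\mu\bigl(\xi(\gamma)-\xi(\beta)\bigr)\bigr\}.
\]
This cut equals $B_{>\beta}$ for $\mu\ll0$ and $B_{<\beta}$ for $\mu\gg0$.
It changes only at the slopes of the lines $L_P$ joining $\beta$ to
another point of $B$. Just before such a slope it equals
$P^\uparrow\cup(B_{>\beta}\cap P)$, and just after it equals
$P^\uparrow\cup(B_{<\beta}\cap P)$. Summing the jumps of $\Theta(H_\mu)$
and applying Lemma~\ref{lem:factor}, we obtain
\[
\Theta(B_{>\beta})-\Theta(B_{<\beta})
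=\sum_{P\ni\beta}
\bigl(\Theta_P(B_{>\beta}\cap P)-\Theta_P(B_{<\beta}\cap P)\bigr)
\Theta(P^\uparrow).
\]

Substitute this into \eqref{eq:telescope}, interchange the sums, and use
\eqref{eq:telescope-P}. The result is the sum of
$D_P(A\cap P)\Theta(P^\uparrow)$ over the planes $P$ meeting $A^c$. Those
not meeting $A$ contribute $D_P(\emptyset)=0$. This proves the first
formula. The second is the first for the coordinates $(\xi,-\eta)$.
\end{proof}

For $P\in\Pi(A)$, let
\begin{equation}\label{eq:new-cuts}
A_P^0=P^\uparrow,\qquad A_P^1=P^\uparrow\cup B_P
\end{equation}
be the cuts given by the open and the closed half-plane above $L_P$. We
abbreviate $M_P^\varepsilon(A\cap P)$ to $M_P^\varepsilon(A)$.

\begin{corollary}\label{cor:slice}
With sums over $P\in\Pi(A)$ and $\varepsilon\in\{0,1\}$, we have
\[
x^{-2}D(A)=\sum_{P,\varepsilon}M_P^\varepsilon(A)\,
\Theta\bigl(A_P^\varepsilon\bigr)
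=\sum_{P,\varepsilon}M_P^\varepsilon(A)\,
\Theta\bigl((A_P^\varepsilon)^c\bigr).
\]
\end{corollary}

\begin{proof}
We have $(A_P^0)^c=P^\downarrow\cup B_P$ and $(A_P^1)^c=P^\downarrow$. By
Lemma~\ref{lem:factor},
\[
\Theta(A_P^1)=R_P\,\Theta(P^\uparrow),\qquad
\Theta\bigl((A_P^0)^c\bigr)=R_P\,\Theta(P^\downarrow).
\]
Insert the first formula of Proposition~\ref{pro:rank-two} into the first
formula of Proposition~\ref{pro:slice}, and the second into the second.
\end{proof}

\section{Nonnegativity and linear relations}\label{sec:main}

\subsection{The two recursions}

For a cut $A$, put $\theta(A)=x^{-1}(\Theta(A)-1)\in\mathcal M[x]$. Define
three elements of $\mathcal M\langle\ba,\bb\rangle$ by
\begin{equation}\label{eq:ZUF}
\begin{gathered}
Z(A)=\langle x^{-2}D(A)\rangle,\qquad
U(A)=\langle\theta(A)\rangle-\bb Z(A),\\
F(A)=1+\bc\,U(A)+\bd\,Z(A).
\end{gathered}
\end{equation}
They do not depend on a choice of coordinates. The splitting of
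$\langle\theta(A)\rangle$ corresponds to the decomposition used in
\cite{Karu13}, and $F(A)$ is modeled on the contribution of a vertex to
Lee's sweep \cite{Lee}. We have $Z(A^c)=Z(A)$ and $Z(\emptyset)=0$.
Hence \eqref{eq:bracket} gives
\[
U(\emptyset)=0,\qquad U(B)=\Psi .
\]

\begin{lemma}\label{lem:Theta-bracket}
For every cut $A$, we have
\begin{equation}\label{eq:Theta-bracket}
\langle\Theta(A)\rangle=1+\ba\,U(A)+\bb\,U(A^c)+\bd\,Z(A).
\end{equation}
\end{lemma}

\begin{proof}
Equation~\eqref{eq:D} can be written as
$\theta(B)=\theta(A)+\theta(A^c)+x\cdot x^{-2}D(A)$. Applying
$\langle\,\cdot\,\rangle$ and using $2\bb+\be=\bc$, we find
\[
\Psi=U(A)+U(A^c)+\bc\,Z(A).
\]
Since $\Theta(A)=1+x\theta(A)$, it follows that
\[
\begin{aligned}
\langle\Theta(A)\rangle
&=1+\bb\Psi+\be\bigl(U(A)+\bb Z(A)\bigr)\\
&=1+(\bb+\be)U(A)+\bb\,U(A^c)+(\bb\bc+\be\bb)Z(A).
\end{aligned}
\]
Here $\bb+\be=\ba$ and $\bb\bc+\be\bb=\bd$.
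\end{proof}

\begin{proposition}\label{pro:recursions}
For every cut $A$ and all coordinates adapted to it, we have
\begin{align}
U(A)&=\sum_{\beta\in A}E_\beta\,F(B_{>\beta}),\label{eq:U}\\
Z(A)&=\sum_{P\in\Pi(A)}\ \sum_{\varepsilon\in\{0,1\}}
M_P^\varepsilon(A)\,F(A_P^\varepsilon).\label{eq:Z}
\end{align}
\end{proposition}

\begin{proof}
Fix $\beta\in B$, and put $H=B_{>\beta}$ and $H'=H\cup\{\beta\}$. Then
\[
\Theta(H')=(1+xE_\beta)\Theta(H),\qquad
\Theta(H^c)=(1+xE_\beta)\Theta\bigl((H')^c\bigr).
\]
Since $E_\beta^2=0$, the second identity implies
$\Theta(H^c)-\Theta((H')^c)=xE_\beta\Theta(H^c)$. Therefore
\[
D(H')-D(H)=xE_\beta\bigl(\Theta(H^c)-\Theta(H)\bigr)
=x^2E_\beta\bigl(\theta(H^c)-\theta(H)\bigr).
\]
As $Z(H^c)=Z(H)$, this gives
\[
Z(H')-Z(H)=E_\beta\bigl(U(H^c)-U(H)\bigr).
\]
We also have $\theta(H')-\theta(H)=E_\beta\Theta(H)$. By
\eqref{eq:Theta-bracket},
\[
\begin{aligned}
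U(H')-U(H)
&=E_\beta\bigl(\langle\Theta(H)\rangle-\bb\,U(H^c)+\bb\,U(H)\bigr)\\
&=E_\beta\bigl(1+\bc\,U(H)+\bd\,Z(H)\bigr)=E_\beta F(H).
\end{aligned}
\]
Summing over $\beta\in A$ and using $U(\emptyset)=0$ proves \eqref{eq:U}.

For \eqref{eq:Z}, put
\[
\begin{gathered}
X=\sum_{P,\varepsilon}M_P^\varepsilon(A)\,U(A_P^\varepsilon),\qquad
X'=\sum_{P,\varepsilon}M_P^\varepsilon(A)\,U\bigl((A_P^\varepsilon)^c\bigr),\\
Y=\sum_{P,\varepsilon}M_P^\varepsilon(A)
\bigl(1+\bd\,Z(A_P^\varepsilon)\bigr).
\end{gathered}
\]
Apply $\langle\,\cdot\,\rangle$ to the two formulas of
Corollary~\ref{cor:slice}. By \eqref{eq:bracket} and
\eqref{eq:Theta-bracket}, they become
\[
Z(A)=Y+\ba X+\bb X'=Y+\ba X'+\bb X .
\]
Thus $\be(X-X')=0$. The ring $\Z\langle\ba,\bb\rangle$ has no zero
divisors, so $X=X'$. It follows that $Z(A)=Y+\bc X$, which is
\eqref{eq:Z}.
\end{proof}

\subsection{Thickened paths}

Choose adapted coordinates for each cut. In a step starting at a cut $A$,
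the sets $B_{>\beta}$ and $A_P^\varepsilon$ refer to the coordinates
chosen for $A$.

\begin{definition}\label{def:thickened-path}
Let $y\in J$ and let $A$ be a cut. There are two kinds of steps from
$(y,A)$.
\begin{enumerate}
\item A \emph{$\bc$-step} is an edge $y\xrightarrow{\beta}z$ in $J$ with
$\beta\in A$. It leads to $(z,B_{>\beta})$.
\item A \emph{$\bd$-step} is a path $y\to w\to z$ in $J$ that crosses
$A\cap P$ in the sense of Definition~\ref{def:crossing}, where $P$ is the
plane spanned by its two labels. It leads to $(z,A_P^\varepsilon)$, where
$\varepsilon$ is the mark of $z$ with respect to $P$.
\end{enumerate}
Let $\bfm=\bfm_1\cdots\bfm_k$ with $\bfm_i\in\{\bc,\bd\}$. A
\emph{thickened path of type $\bfm$} from $u$ to $v$ is a sequence of
consecutive steps of kinds $\bc,\bfm_1,\ldots,\bfm_k$ that starts at
$(u,B)$ and ends at the vertex $v$.
\end{definition}

In a $\bd$-step, the crossing condition forces $P\in\Pi(A)$. A thickened
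path is determined by its type and its underlying Bruhat path.

\begin{theorem}\label{thm:count}
For every cut $A$, the entries of $F(A)$, $U(A)$, and $Z(A)$ belong to
$\N\langle\bc,\bd\rangle$. The coefficient of a $\bc\bd$-monomial $\bfm$
in $\Psi_{u,v}$ is the number of thickened paths of type $\bfm$ from $u$
to $v$. In particular, $\Psi_{u,v}\in\N\langle\bc,\bd\rangle$.
\end{theorem}

\begin{proof}
Substituting \eqref{eq:U} and \eqref{eq:Z} into \eqref{eq:ZUF} gives
\[
F(A)_{y,z}=\delta_{y,z}
+\bc\sum_{\bc\text{-steps}}F(A')_{y',z}
+\bd\sum_{\bd\text{-steps}}F(A')_{y',z}.
\]
The sums run over the steps from $(y,A)$, and $(y',A')$ denotes the pair
to which a step leads. Every step satisfies $\ell(y')>\ell(y)$. We use
descending induction on $\ell(y)$, for all cuts at once. It shows that
$F(A)_{y,z}$ is the sum of the $\bc\bd$-monomials spelled by the sequences
of consecutive steps from $(y,A)$ to the vertex $z$.

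Thus $F(A)$ has entries in $\N\langle\bc,\bd\rangle$. By
Proposition~\ref{pro:recursions}, so do $U(A)$ and $Z(A)$. Finally,
\[
\Psi=U(B)=\sum_{\beta\in B}E_\beta\,F(B_{>\beta}),
\]
and the $(u,v)$-entry of the right-hand side enumerates the thickened
paths by type.
\end{proof}

Write $f\ge g$ if $f-g\in\N\langle\bc,\bd\rangle$.

\begin{corollary}\label{cor:monotone}
For $u\le z<v$, we have $\Psi_{u,v}\ge\Rt_{u,z}(\bc)\,\Psi_{z,v}$.
\end{corollary}

\begin{proof}
We may assume that $u<z$. Let
$H=\{\beta\in B\mid z^{-1}\beta\in\Phi^+\}$. It contains the labels of
all edges in $J$ leaving $z$, and no label of an edge entering $z$.

We first choose the separators so that $H$ is a cut. The linear form
$\beta\mapsto\operatorname{ht}(z^{-1}\beta)$ is positive on $H$ and
negative on $H^c$. It equals $\deg_1-\deg_3$ for suitable $n_{p,s}>1$.
A small perturbation makes the separators generic and preserves these
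finitely many signs. The first coordinate of $\RR^2$ minus $1$ then
defines $H$.

Choose coordinates $(\xi,\eta)$ adapted to $H$, with $\xi$ injective on
$\Phi^+$, and use the reflection order induced by $\xi$. Each final
segment $A$ of $B$ is defined by a translate of $\xi$. For such $A$ and
$u\le y<z$, equation~\eqref{eq:U} and Theorem~\ref{thm:count} give
\[
U(A)_{y,v}\ge\bc\sum U(B_{>\beta})_{y',v},
\]
where the sum is over the edges $y\xrightarrow{\beta}y'$ with $\beta\in A$
and $y'\le z$. Start with $y=u$ and $A=B$, and iterate until the vertex
$z$ is reached. We obtain
\[
\Psi_{u,v}\ge\sum_\Delta\bc^{|\Delta|}\,U(B_{>\beta(\Delta)})_{z,v}.
\]
Here $\Delta$ runs over the increasing paths from $u$ to $z$, and
$\beta(\Delta)$ is the last label of $\Delta$.

Since $\beta(\Delta)\notin H$, the set $B_{>\beta(\Delta)}$ contains $H$.
The row of $E_\beta$ indexed by $z$ vanishes for $\beta\notin H$. Hence
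\eqref{eq:U} gives $U(B_{>\beta(\Delta)})_{z,v}=U(B)_{z,v}=\Psi_{z,v}$.
Theorem~\ref{thm:dyer} completes the proof.
\end{proof}

Let $\operatorname{des}(\Delta)$ be the number of letters $\bb$ in
$\dw(\Delta)$. Ferroni--Matherne--Vecchi identified the polynomial in the
next corollary with the Chow polynomial of $[u,v]$. They also observed
that its $\gamma$-positivity would follow from the Billera--Brenti
conjecture \cite{FMV}.

\begin{corollary}
Let $u<v$ and $\ell(v)-\ell(u)=n+1$. The sum of
$x^{(n+1-|\Delta|)/2+\operatorname{des}(\Delta)}$ over all paths $\Delta$
from $u$ to $v$ is an $\N$-linear combination of the polynomials
$x^i(1+x)^{n-2i}$.
\end{corollary}

\begin{proof}
Set $\ba=1$ and $\bb=x$. A $\bc\bd$-monomial of degree $n-2j$ with $k$
letters $\bd$ contributes its coefficient in $\Psi_{u,v}$ times
$x^j(2x)^k(1+x)^{n-2j-2k}$.
\end{proof}

\subsection{Two explicit examples}

\begin{example}[Thickened paths in type $A_2\times A_1$]
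Let $W=\langle s,t\rangle\times\langle r\rangle$ with $sts=tst$, and take
$u=1$ and $v=stsr$. The points $\alpha=\alpha_s$,
$\beta=\alpha_s+\alpha_t$, and $\gamma=\alpha_t$ lie on a line $L$, which
does not contain $\delta=\alpha_r$. Choose $\xi$ with
$\xi(\alpha)<\xi(\delta)<\xi(\beta)<\xi(\gamma)$, and use its translates
for the final segments of this order.

The label sequences $(\delta,\beta)$, $(\alpha,\delta,\beta,\gamma)$, and
$(\alpha,\beta,\delta,\gamma)$ give the only thickened paths of types
$\bc$, $\bc^3$, and $\bc\bd$, respectively. A thickened path of type
$\bd\bc$ must begin with the label $\delta$, which leads to
$(r,\{\beta,\gamma\})$. There are two $\bd$-steps from this pair:
\[
r\longrightarrow sr\longrightarrow str,\qquad
r\longrightarrow sr\longrightarrow tsr .
\]
In both cases, the label of the remaining edge lies on $L$. Exactly one of
the companions $str$ and $tsr$ has mark $1$ and receives the closed
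half-plane. Only that one admits the last $\bc$-step. Hence
\[
\Psi_{u,v}=\bc^3+\bc\bd+\bd\bc+\bc .
\]
\end{example}

\begin{example}[A linear order is not enough]
A labeled acyclic graph is \emph{balanced} if any two vertices are joined
by equally many increasing and decreasing paths of each length. This
condition ensures that a $\bc\bd$-index exists \cite{ER20}, but it does not
ensure nonnegativity. Label the covering relations among the subsets of
$\{1,2,3\}$ so that the maximal chains have the following labels.
\[
\begin{array}{c|cccccc}
\text{chain}&1,12&2,12&2,23&3,23&3,13&1,13\\ \hline
\text{labels}&1,2,3&5,4,3&5,6,7&11,0,7&11,9,8&1,10,8
\end{array}
\]
Each interval of length two has one increasing and one decreasing chain,
and the whole poset has two of each. The descent words add up to
$2\ba\ba+2\bb\bb+\ba\bb+\bb\ba=2\bc^2-\bd$.
\end{example}

\subsection{The spanning theorem}

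In this subsection, the group and the interval vary. An interval $[u,v]$
with $u<v$ is \emph{anchored} at $K\subseteq S$ if
$[u,v]\cap W_K=\{u\}$. We thicken such an interval in two ways. Let
$W'=W\times\langle\tau\rangle$, where $\tau$ is a new Coxeter generator.
Let $W''$ be obtained by adjoining a generator $\sigma$ that commutes with
$K$ and satisfies no braid relation with $S\setminus K$. We consider
\[
[u,v\tau]\subseteq W',\qquad [\sigma u,\sigma v\sigma]\subseteq W''.
\]
These are analogs of the pyramid and the prism over a polytope. For
polytopes, the formulas below and the ensuing generation argument are due
to Ehrenborg--Readdy \cite{ER98} and Billera--Ehrenborg--Readdy
\cite{BER}. Adjoining generators to Bruhat intervals was used in
\cite{Reading,BC}. The role of $K$ is to allow the second construction to
be iterated.

Let $\partial$ be the derivation of $\Z\langle\ba,\bb\rangle$ with
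$\partial\ba=\ba\bb$ and $\partial\bb=\bb\ba$. Then $\partial\bc=\bd$ and
$\partial\bd=\bd\bc$, so $\partial\mathcal A_k\subseteq\mathcal A_{k+1}$.

\begin{lemma}\label{lem:prism}
Let $[u,v]$ be anchored at $K$. Then $[u,v\tau]$ is anchored at $K$, and
$[\sigma u,\sigma v\sigma]$ is anchored at $K\cup\{\sigma\}$. Both have
length $\ell(v)-\ell(u)+1$. Moreover,
\begin{align}
\Psi_{u,v\tau}&=\bc\,\Psi_{u,v}+\partial\Psi_{u,v},\label{eq:pyramid}\\
2\Psi_{u,v\tau}-\Psi_{\sigma u,\sigma v\sigma}&=\bc\,\Psi_{u,v}.
\label{eq:prism}
\end{align}
\end{lemma}

\begin{proof}
The interval $[u,v\tau]$ is $[u,v]\times\{1,\tau\}$, so it has the stated
length and anchor. Extend a reflection order of $W$ by placing
$\alpha_\tau$ first. A path from $u$ to $v\tau$ is obtained from a unique
path from $u$ to $v$ by inserting the label $\alpha_\tau$ at one place. If
the latter path has descent word $f$, these insertions contribute
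$\ba f+\partial_0f+f\bb$, where $\partial_0$ is the derivation with
$\partial_0\ba=\partial_0\bb=\bb\ba$. The derivation
$f\mapsto\partial_0f+f\bb-\bb f$ agrees with $\partial$ on $\ba$ and
$\bb$. This proves \eqref{eq:pyramid}.

The group $W''$ is the amalgamated product of $W$ and
$W_K\times\langle\sigma\rangle$ over $W_K$. Hence $\sigma$ commutes with
$y\in W$ only if $y\in W_K$. Deleting the letters $\sigma$ defines a
homomorphism $W''\to W$, and counting them defines a homomorphism
$W''\to\Z/2$. It follows that the elements
\[
\sigma^iy\sigma^j\qquad(y\in W\setminus W_K,\ \ i,j\in\{0,1\})
\]
are pairwise distinct and have length $\ell(y)+i+j$. By the subword
property, the elements below $\sigma^iy\sigma^j$ are the
$\sigma^{i'}y'\sigma^{j'}$ with $y'\le y$, $i'\le i$, and $j'\le j$. Since
$\sigma u=u\sigma$ and $[u,v]\cap W_K=\{u\}$, we obtain
\[
[\sigma u,\sigma v\sigma]=\{\sigma u\}\sqcup
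\{\sigma y,\ y\sigma,\ \sigma y\sigma\mid u<y\le v\}.
\]
This interval also has the stated length and anchor.

Let $u\le y\le z\le v$ with $z\ne u$. The recursion
\eqref{eq:R-recursion} and its right-handed version give
\[
\begin{gathered}
\Rt_{\sigma y,\sigma z}=\Rt_{y\sigma,z\sigma}=\Rt_{y,z},\\
\Rt_{\sigma y,\sigma z\sigma}=\Rt_{y,z\sigma}=x\Rt_{y,z},\qquad
\Rt_{y\sigma,\sigma z\sigma}=\Rt_{y,\sigma z}=x\Rt_{y,z}.
\end{gathered}
\]
If $y\ne u$, they also give
$\Rt_{\sigma y\sigma,\sigma z\sigma}=\Rt_{y,z}$. In $W'$, we have
$\Rt_{y\tau,z\tau}=\Rt_{y,z}$ and $\Rt_{y,z\tau}=x\Rt_{y,z}$ for all
$y,z\in W$.

Thus, for $u<y\le v$, the map $z\mapsto\sigma z$,
$z\tau\mapsto\sigma z\sigma$ is a poset isomorphism
$[y,v\tau]\to[\sigma y,\sigma v\sigma]$ preserving all polynomials $\Rt$.
The same holds with $z\sigma$ and $y\sigma$ in place of $\sigma z$ and
$\sigma y$. By Lemma~\ref{lem:chain},
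\[
\Psi_{\sigma y,\sigma v\sigma}=\Psi_{y\sigma,\sigma v\sigma}
=\Psi_{y,v\tau},\qquad
\Psi_{\sigma y\sigma,\sigma v\sigma}=\Psi_{y\tau,v\tau}=\Psi_{y,v}.
\]
The equality $\Psi_{y\tau,v\tau}=\Psi_{y,v}$ holds for $y=u$ as well.

Put $X=\sum_{u<y\le v}\theta_{u,y}(\be)\,\bb\,\Psi_{y,v\tau}$, and apply
\eqref{eq:chain} to the two thickened intervals. In $[u,v\tau]$, the
vertices $y$ with $u<y\le v$ contribute $X$. The corresponding vertices
$y\tau$ contribute $\be\Psi_{u,v}$, and $u\tau$ contributes
$\bb\Psi_{u,v}$. In $[\sigma u,\sigma v\sigma]$, the vertices $\sigma y$
contribute $X$, as do the vertices $y\sigma$. The vertices
$\sigma y\sigma$ contribute $\be\Psi_{u,v}$. Hence
\[
\Psi_{u,v\tau}=X+(\be+\bb)\Psi_{u,v},\qquad
\Psi_{\sigma u,\sigma v\sigma}=2X+\be\Psi_{u,v}.
\]
Since $\be+2\bb=\bc$, this proves \eqref{eq:prism}.
\end{proof}

\begin{theorem}\label{thm:span}
For every $n\ge0$, the abelian group $\mathcal P_n$ is generated by the
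complete $\bc\bd$-indices of the anchored intervals of length $n+1$ in
right-angled Coxeter groups.
\end{theorem}

\begin{proof}
Let $\mathcal L_n$ be the group generated by these indices. By
Theorem~\ref{thm:BB}, it is contained in $\mathcal P_n$. The interval
$[1,s]$ is anchored at $\emptyset$, so $\mathcal L_0=\Z=\mathcal P_0$.
Suppose that $\mathcal L_n=\mathcal P_n$.

If $W$ is right-angled, then so are $W'$ and $W''$.
Lemma~\ref{lem:prism} therefore shows that $\mathcal L_{n+1}$ contains
$\bc\,\mathcal P_n$ and $\partial\mathcal P_n$. A monomial of positive
degree in $\mathcal P_{n+1}$ has the form $\bc\bfm$ or $\bd\bfm$. In the
first case, $\bfm\in\mathcal P_n$. In the second case, $\bc\bfm$ and
$\partial\bfm$ belong to $\mathcal P_n$, and
\[
\bd\bfm=\partial(\bc\bfm)-\bc\,\partial\bfm .
\]
Thus $\mathcal L_{n+1}$ contains every monomial of positive degree in
$\mathcal P_{n+1}$.

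It remains to obtain the constant $1$ when $n+1=2j$ is even. Insert a
separator $\sigma$ between consecutive letters of the nonreduced word
$t^{j+1}$. In the infinite dihedral group $\langle t,\sigma\rangle$, the
resulting word $t\sigma t\cdots\sigma t$ is reduced. It represents a
reflection $v$ of length $n+2$. The interval $[1,v]$ is anchored at
$\emptyset$, and the edge $1\to v$ shows that $\Psi_{1,v}$ has constant
term $1$. Subtracting its terms of positive degree gives
$1\in\mathcal L_{n+1}$.
\end{proof}

\appendix
\section{Roots and R-polynomials}\label{sec:appendix}

Our conventions follow \cite{BjB}, except that edges are labeled by left
multiplication. Inversion in $W$ exchanges the left and right labelings
and preserves the polynomials $\Rt$. By Lemma~\ref{lem:chain}, both
labelings give the same complete $\bc\bd$-index.

\subsection{Roots}

The space $V$ has basis $(\alpha_s)_{s\in S}$. Its bilinear form is given
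by $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$, where $m_{st}$ is the order of
$st$. The reflection in a root $\beta$ is
$s_\beta(\lambda)=\lambda-2(\lambda,\beta)\beta$. The height
$\operatorname{ht}$ is the linear form with value $1$ on each $\alpha_s$.
For $\beta\in\Phi^+$ and $y\in W$, we have $\ell(s_\beta y)>\ell(y)$ if
and only if $y^{-1}\beta\in\Phi^+$.

For $K\subseteq S$, the subgroup generated by $K$ is denoted by $W_K$. The
system is \emph{right-angled} if $m_{st}\in\{2,\infty\}$ for all $s\ne t$.
The \emph{length} of an interval $[u,v]$ is $\ell(v)-\ell(u)$. The
\emph{subword property} states that the elements below $z$ are the
products of the subwords of any fixed reduced word for $z$.

\subsection{R-polynomials}

The polynomials $\Rt_{y,z}(x)$ satisfy $\Rt_{y,y}=1$, and $\Rt_{y,z}=0$
unless $y\le z$. If $s\in S$ and $sz<z$, then
\begin{equation}\label{eq:R-recursion}
\Rt_{y,z}=
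\begin{cases}
\Rt_{sy,sz},&sy<y,\\
\Rt_{sy,sz}+x\,\Rt_{y,sz},&sy>y.
\end{cases}
\end{equation}
The same recursion holds for multiplication on the right; see
\cite[Section~5.3]{BjB}. The $R$-polynomial of Kazhdan--Lusztig is
$q^{(\ell(z)-\ell(y))/2}\,\Rt_{y,z}(q^{1/2}-q^{-1/2})$.

\end{document}
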